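\documentclass[12pt,twoside,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prg}[thm]{}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Cc}{{\mathbb C}}
\newcommand{\Zz}{{\mathbb Z}}
\newcommand{\Qq}{{\mathbb Q}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Pp}{{\mathbb P}}
\newcommand{\Rr}{{\mathbb R}}
\newcommand{\Ee}{{\mathbb E}}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Degree of Contact and Exceptional Hypersurfaces]
{The Degree of Contact and the Number of Exceptional Hypersurfaces}
\author{Claude}
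\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Introduction}
By Schmidt's Subspace Theorem \cite{Sc} and its extension by Faltings and
W\"ustholz \cite{FW}, the rational points of a projective variety $X$ that
satisfy a sufficiently strong system of diophantine inequalities are not Zariski
dense. Ferretti \cite{Fe} measured the strength of a system by Mumford's degree
of contact. If the normalized degrees of contact at $s$ places add up to
$1+\delta$, then the solutions of large height lie on a bounded number $c_2$ of
proper subvarieties. How large must $c_2$ be?

For $X$ of dimension $d$ and degree $D$, Evertse and Ferretti obtained a bound
which is exponential in $\delta^{-2d}D^{2d+2}$ (\cite{EF08}, Theorem 2.1; see
also \cite{EF02}), and they asked for bounds polynomial in $\delta^{-1}$ and in
the degree. The obstacle is the linear case. For $R$ linear forms in $n$
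variables, the best bound known to us for the number of exceptional subspaces is
\[
10^6\,2^{2n}n^{10}\delta^{-3}\log(3\delta^{-1}R)\log(\delta^{-1}\log 3R)
\]
(\cite{EF13}, Theorem 2.1). Evertse raised the question of a bound polynomial in
$n$ (\cite{Ev10}, \S2). Stephan's recent extension of \cite{EF13} to sets of
weights \cite{St} retains the factor $2^{2n}$.

We prove that
\[
c_2\ll d^4\delta^{-3}\log(2dD/\delta)\log 2s
\]
hypersurfaces of degree $O(d^2D/\delta)$ suffice (Theorem~\ref{th:X}). This is
polynomial in the dimension and logarithmic in the degree. It follows from a
Subspace Theorem in which the dimension enters the count only through a factor
$\log n$ (Theorem~\ref{th:V}). Under the exact hypotheses of \cite{EF13} we
obtain $O(n^{10}\delta^{-3}\log R)$ subspaces, and for the large solutions in
Roth's theorem we obtain $O(\delta^{-3}\log\deg\xi)$. We also show that the
exceptional heights lie in $O(n^{10}\delta^{-2}\log R)$ intervals $[Q,Q^2]$, and
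that the order $\delta^{-2}\log R$ is best possible among bounds independent of
the number field (Theorem~\ref{th:low}). We do not decide whether the factor
$\log n$ can be removed, nor whether the number of subspaces has order
$\delta^{-3}$ rather than $\delta^{-2}$.

As in Schmidt's proof, we study the flag of successive minima, and as in
\cite{FW} and \cite{EF13} the auxiliary polynomials come from a large deviation
estimate. We use no exterior powers. A multiplicity argument, modelled on the
Product Theorem \cite{Fa}, \cite{Ev95}, joins the flags of minima by a curve to
flags of small height. A variant of a construction of Simpson \cite{Si}
degenerates this curve to the orbit of a unipotent group. On such an orbit Roth's
lemma becomes elementary, and the ratio it requires between successive degrees
does not depend on the number of factors.

\section{Preliminaries}

\begin{prg}
For a place $v$ of a number field $L$, let $|\cdot|_v$ extend the usual or a
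$p$-adic absolute value of $\Qq$. Put $\nu_v=[L_v:\Qq_v]/[L:\Qq]$ and
$\int f=\sum_v\nu_vf(v)$. This integral is unchanged when $f$ is pulled back to a
finite extension of $L$. For a vector $x$, let $|x|_v$ be the Euclidean norm if
$v$ is infinite and the maximum norm otherwise, and put $h(x)=\int\log|x|_v$. The
height $h(U)$ of a subspace of $\Qb^n$ is that of its Pl\"ucker vector, and the
height $h(X)$ of a variety is that of its Chow form. For a matrix or a linear
form with entries $y_i$, put $h^+=\int\log\max(1,\max_i|y_i|_v)$. Unless stated
otherwise, the constants in $\ll$ and $O(\cdot)$ are absolute and effective.
\end{prg}

\begin{prg}
Let $X\subseteq\Pp^N$ be a geometrically irreducible variety of dimension
$d\geq1$ and degree $D$ over a number field $K$, with Hilbert function $H_X$.
Give weights $r_0\geq\dots\geq r_N\geq0$ to a basis $l_0,\dots,l_N$ of linear
forms. Let $w_{\bf r}(k)$ be the largest total weight of a basis of the degree
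$k$ part of the coordinate ring of $X$ consisting of monomials in the $l_i$. The
limit
\[
E=\lim_{k\to\infty}\frac{w_{\bf r}(k)}{kH_X(k)}
\]
exists, and $(d+1)DE$ is the Chow weight, or degree of contact (\cite{Mu}, \S2;
\cite{EF02}). In \cite{Fe} the smallest total weight is used instead. That gives
a number at most $E$, so our hypothesis below is implied by the one made there.
By \cite{EF02}, Theorem 4.1,
\begin{equation}\label{hilb}
\frac{w_{\bf r}(k)}{kH_X(k)}\geq E-\frac{(2d+1)D}{k}\,r_0\qquad(k>D).
\end{equation}
\end{prg}

\begin{prg}
Let $L$ be a finite extension of $K$ and $\Sigma$ a set of $s$ places of $L$. For
$v\in\Sigma$ fix a basis $l_{v,0},\dots,l_{v,N}$ over $L$ with weights
$r_{v,0}\geq\dots\geq r_{v,N}\geq0$, and let $E_v$ be the corresponding limit.
Consider the system
\begin{equation}\label{system}
\nu_v\log\frac{|l_{v,i}(x)|_v}{|x|_v}\leq-r_{v,i}h(x)
\qquad(v\in\Sigma,\ 0\leq i\leq N),\qquad x\in X(K).
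\end{equation}
Put $H_0=1+\log(N+1)+h(X)+\max h^+(l_{v,i})$.

\begin{thm}\label{th:X}
Suppose that $\sum_{v\in\Sigma}E_v\geq1+\delta$, where $0<\delta\leq1$. Put
$k=\lceil(8d+4)(d+1)D/\delta\rceil$ and $n=H_X(k)\leq D(k+1)^d$.
\begin{enumerate}
\item There is an effectively computable $c_1$, depending only on $d$, $D$,
$\delta$, $s$ and $H_0$, such that the solutions of \eqref{system} with
$h(x)\geq c_1$ lie on
\[
c_2\ll d^4\delta^{-3}\log(2dD/\delta)\log2s
\]
hypersurfaces of degree $k$, defined over $K$ and not containing $X$.
\item The solutions with $h(x)\geq n^{O(1)}sH_0$ lie on
$O(d^3n^7\delta^{-3}\log2s)$ such hypersurfaces.
\end{enumerate}
\end{thm}

\begin{remark}
For fixed $d$, both bounds in (2) are polynomial in $D$ and $\delta^{-1}$. The
degree $k$ comes from \eqref{hilb}, as in \cite{EF08}. The theorem in \cite{Fe}
asserts that the exceptional subvarieties have degree at most $D$. We show in
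\ref{prg:cone} that this part of its statement does not hold.
\end{remark}
\end{prg}

\begin{prg}\label{prg:twist}
Let $V=\Qb^n$ with $n\geq2$. A \emph{type} is a pair $(l,b)$, where
$l=(l_1,\dots,l_n)$ is a basis of linear forms over $L$ and
$1\geq b_1\geq\dots\geq b_n\geq0$. Fix $\rho\geq2$, $H\geq1$, and a set of at
most $\rho$ types, each with $h^+(l)\leq H$. For every place $v$ of $L$ choose a
basis $l_v$ occurring in this set and weights
\[
c_v=\sum_b\theta_{v,b}\,b\in\Rr^n,
\]
where $b$ runs over the vectors such that $(l_v,b)$ is one of the fixed types. We
require that $\theta_{v,b}\geq0$, that almost all $\theta_{v,b}$ vanish, and that
$\int\sum_b\theta_{v,b}\leq1$. For $t\geq0$ define
\[
\|x\|_{t,v}=\bigl|\bigl(e^{tc_{v,i}}l_{v,i}(x)\bigr)_{i}\bigr|_v,\qquad
h_t(x)=\int\log\|x\|_{t,v}.
\]
Here the real factors multiply the absolute values of the coordinates.

A subquotient $W$ of $V$ carries the induced norms, and $h_t(W)$ denotes the
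height of a generator of $\det W$. We use the following standard facts (see
\cite{GR}). For subspaces of $W$,
\begin{equation}\label{submod}
h_t(U'/U)=h_t(U')-h_t(U),\qquad h_t(S+U)+h_t(S\cap U)\leq h_t(S)+h_t(U).
\end{equation}
The same holds for $h$. In particular $h_t(W)\leq\sum h_t(x_i)$ for every basis
$(x_i)$ of $W$. Conversely, by Zhang's theorem on successive minima (\cite{Zh},
Theorem 5.2), some basis over $\Qb$ satisfies
\begin{equation}\label{zhang}
\textstyle\sum_i h_t(x_i)\leq h_t(W)+n\log n.
\end{equation}
(The constant leaves room to move the factors $e^{tc_{v,i}}$ into the value
groups.)
\end{prg}

\begin{prg}
For $U\subseteq V$ put $w(U)=\int\max_I\sum_{i\in I}c_{v,i}$, where $I$ runs over
the sets such that the $l_{v,i}$, $i\in I$, restrict to a basis of the dual of
$U$. Thus $w(U)=\lim_{t\to\infty}h_t(U)/t$. Let
\[
\mu=\max_{U\neq V}\frac{w(V)-w(U)}{n-\dim U},
\qquad\text{so that}\qquad\frac{w(V)}n\leq\mu\leq1.
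\]
There is a unique subspace $T$ of least dimension attaining the maximum. It is
defined over $L$, and $h(T)\leq4^n(H+\log n)$ (\cite{EF13}, Lemma 15.2 and
Proposition 17.5). We study the inequality
\begin{equation}\label{ineq}
h_t(x)\leq(\mu-\delta)t,\qquad x\in V\setminus\{0\}.
\end{equation}

\begin{thm}\label{th:V}
Let $0<\delta\leq1$.
\begin{enumerate}
\item The numbers $t\geq H$ for which \eqref{ineq} has a solution outside $T$ lie
in $O(n^7\delta^{-2}\log\rho)$ intervals of the form $[u,2u]$.
\item There are $t_0\leq H\rho^{(n/\delta)^{O(1)}}$ and
\[
O(\delta^{-3}\log n\log\rho)
\]
proper subspaces of $V$, defined over $L$, such that for each $t\geq t_0$ one of
them contains all solutions of \eqref{ineq}.
\end{enumerate}
\end{thm}

Sections 2--6 prove this theorem, and Theorem~\ref{th:X} is deduced in Section 7.
\end{prg}

\section{Weighted Flags}

\begin{prg}
A basis $e_1,\dots,e_p$ of a vector space $W$ and real weights
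$\lambda_1,\dots,\lambda_p$ define a \emph{weighted flag} $G$. This is the
filtration whose members are the spaces $\langle e_i:\lambda_i\leq y\rangle$,
$y\in\Rr$. We call the basis adapted to $G$. Every subquotient inherits a
weighted flag. Let $G(U)$ be the sum of the weights induced on a subspace $U$.
The sum of the weights on $U'/U$ is then $G(U')-G(U)$.

The number $G(U)$ is the maximum of $\sum_{i\in I}\lambda_i$ over the sets $I$
that index nonzero Pl\"ucker coordinates of $U$. If
$\lambda_1\leq\dots\leq\lambda_p$, then also
\begin{equation}\label{abel1}
G(U)=\lambda_p\dim U-\sum_{i<p}(\lambda_{i+1}-\lambda_i)
\dim\bigl(U\cap\langle e_1,\dots,e_i\rangle\bigr).
\end{equation}
Hence $G(S+U)+G(S\cap U)\leq G(S)+G(U)$, and $G(U)$ cannot increase when $G$ is
specialized.

Two weighted flags $G,G'$ have a common adapted basis, and the pairs of weights
$(\lambda_i,\lambda'_i)$ are determined by the dimensions of the intersections of
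their members. With $\|\cdot\|$ the Euclidean norm, put
\[
\dist(G,G')=\|\lambda-\lambda'\|,\qquad
\sep(G,G')=\max_{U\neq0}\frac{|G(U)-G'(U)|}{\sqrt{\dim U}}.
\]
The function $\sep$ satisfies the triangle inequality, and the description by
Pl\"ucker coordinates gives $\sep\leq\dist$. If $\lambda$ is increasing, summation
by parts gives
\begin{equation}\label{abel2}
\sum_i\lambda_i\lambda_i'=\lambda_pG'(W)-\sum_{i<p}(\lambda_{i+1}-\lambda_i)\,
G'(\langle e_1,\dots,e_i\rangle).
\end{equation}
\end{prg}

\begin{prg}
Let $C$ be a smooth irreducible complex curve, $\tau\in\Cc(C)$ a nonconstant
function, and $\partial=d/d\tau$. Fix $\lambda\in\Rr^p$ and a morphism
$C\to GL_p$. Its columns, with weights $\lambda$, define weighted flags $G_z$ on
$\Cc^p$ for $z\in C$, and a weighted flag $G$ on $\Cc(C)^p$.

\begin{lem}\label{lem:flag}
There are a basis $e=(e_1,\dots,e_p)$ adapted to $G$ with weights $\lambda$,
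integers $\kappa_1,\dots,\kappa_p$, and $\zeta\in\Cc$ with the following
properties. Write $\partial e=e\Omega$. Let $\Phi$ be the endomorphism whose
matrix in the basis $e$ has the entries $\Omega_{ii'}$ for
$\kappa_i=\kappa_{i'}+1$ and zeros elsewhere. Put
$\Delta=\dist(G,\exp(\zeta\Phi)G)$. Then
\begin{enumerate}
\item $\Omega_{ii'}=0$ if $\kappa_i>\kappa_{i'}+1$;
\item $\Phi_{ii'}=0$ if $|\lambda_i-\lambda_{i'}|>\Delta$;
\item $\sep(G_z,G_{z'})\leq\sqrt2\,\Delta$ for all $z,z'\in C$.
\end{enumerate}
\end{lem}

\begin{proof}
The $\partial$-stable subspaces of $\Cc(C)^p$ are the constant ones, that is,
those defined over $\Cc$. Put $W_0=0$. Among the constant subspaces strictly
containing $W_{a-1}$, let $W_a$ minimize the mean weight $\mu_a$ of $G$ on
$W_a/W_{a-1}$, and have the largest dimension subject to this. Then
$\mu_1<\mu_2<\cdots$. Let $\Pi$ be the weighted flag with members $W_a$ and
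weights $\mu_a$, and put $y=\dist(G,\Pi)^2$. Thus $y=\sum y_a$, where $y_a$ is
the sum of the squared deviations from $\mu_a$ of the weights of $G$ on
$W_a/W_{a-1}$. Since $G_z(W_a)\leq G(W_a)$, formula \eqref{abel2} applied to
$\Pi$ gives $\dist(G_z,\Pi)^2\leq y$. Therefore
\begin{equation}\label{radius}
\sep(G_z,G_{z'})\leq2\sqrt y.
\end{equation}

Consider one quotient $W=W_a/W_{a-1}$ and subtract $\mu_a$ from its weights. Then
$G(W)=0$, and $G(U)\geq0$ for every $\partial$-stable $U\subseteq W$. Call a
finite increasing filtration $(F_\kappa)_{\kappa\in\Zz}$ from $0$ to $W$
\emph{transversal} if $\partial F_\kappa\subseteq F_{\kappa+1}$ for all $\kappa$,
and call $\sum_\kappa G(F_\kappa)$ its energy. A repeated term
$F_\kappa=F_{\kappa+1}$ is $\partial$-stable, so deleting one copy preserves
transversality and does not raise the energy. The filtrations with no repeated
term other than $0$ and $W$ have only finitely many energies. Hence there is a
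transversal $F$ of least energy.

On $\operatorname{gr}W=\bigoplus F_\kappa/F_{\kappa-1}$ the derivation induces a
linear map $\Phi$ of degree one, and $G$ induces a weighted flag, again denoted
by $G$. A graded $\Phi$-stable subspace has the form
$U=\bigoplus F'_\kappa/F_{\kappa-1}$ with $F'$ transversal. So
\[
G(U)=\sum_\kappa G(F'_\kappa)-\sum_\kappa G(F_\kappa)\geq0.
\]

For an arbitrary subspace $U$ of $\operatorname{gr}W$, let $f(U)$ be the value of
$(\exp(\zeta\Phi)G)(U)$ for all but finitely many $\zeta\in\Cc$. The function $f$
is submodular, so it has a unique smallest minimizer. It is invariant under the
maps $\exp(\zeta\Phi)$. It is also invariant under the action of $\Cc^*$ given by
the grading, which fixes $G$ and rescales $\Phi$. The smallest minimizer is
therefore graded and $\Phi$-stable, and there $f=G\geq0$. Hence $f\geq0$
everywhere. Apply this to the members of $G$. For general $\zeta$ and
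$G'=\exp(\zeta\Phi)G$, the sum \eqref{abel2} is then at most $0$, so
$\dist(G,G')^2\geq2y_a$.

Shift the indices of the filtrations $F$ so that those used for $W_a/W_{a-1}$
precede those used for $W_{a+1}/W_a$. They combine to a transversal filtration of
$\Cc(C)^p$. Let $e$ be adapted both to this filtration, with indices $\kappa_i$,
and to $G$. Then (1) holds, and $\Phi$ is the direct sum of the maps just
considered. So $\Delta^2\geq2y$ for general $\zeta$. Two weights belonging to the
same quotient differ by at most $\sqrt{2y}$, which gives (2). Finally (3) follows
from \eqref{radius}.
\end{proof}

\begin{remark}
The filtration $F$ is an analogue of Simpson's Griffiths-transverse filtration
with semistable graded Higgs bundle \cite{Si}. The passage from $f$ to an
invariant subspace is in the spirit of \cite{KP}.
\end{remark}
\end{prg}

\section{Degeneration}

\begin{prg}\label{prg:Z}
For $j=1,\dots,m$ fix positive integers $n_j\leq n$ and $r_j$, and weights
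$\lambda_j\in\Rr^{n_j}$. Let $\Pc$ be the space of polynomials in blocks $u_j$ of
$n_j$ variables which are homogeneous of degree $r_j$ in $u_j$. The \emph{weight}
of a monomial $u^\alpha$ is $\lambda\cdot\alpha=\sum_j\lambda_j\cdot\alpha_j$.
For $g=(g_j)\in\Gamma=\prod GL_{n_j}$ and $P\in\Pc$ write
\[
P(g_1u_1,\dots,g_mu_m)=\sum_\alpha c_{P,\alpha}(g)\,u^\alpha.
\]
Given a subspace $A\subseteq\Pc$ and $\sigma\in\Rr$, put
\[
Z(\sigma)=\{g\in\Gamma:\ c_{P,\alpha}(g)=0\text{ whenever }P\in A
\text{ and }\lambda\cdot\alpha<\sigma\}.
\]
Let $G_j(g)$ be the weighted flag given by the columns of $g_j$ with weights
$\lambda_j$. Whether $g$ lies in $Z(\sigma)$ depends only on these flags.

The next proposition takes the place of Roth's lemma. If the flags can be moved
together inside $Z(\sigma)$, then after a degeneration they can be moved
independently.

\begin{prop}\label{pr:geom}
Suppose that $r_{j+1}+\dots+r_m\leq r_j/(12n^2)$ for all $j$, and that $\xi$ and
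$\eta$ lie on an irreducible subvariety of $Z(\sigma)$. Then there are
rearrangements $\lambda_j'$ of $\lambda_j$ such that the numbers
$\Delta_j=\|\lambda_j-\lambda'_j\|$ satisfy
$\sep(G_j(\xi),G_j(\eta))\leq\sqrt2\,\Delta_j$ and
\[
\dim A\leq\#\Bigl\{\alpha:\ \sum_j\min(\lambda_j\cdot\alpha_j,\,
\lambda_j'\cdot\alpha_j)\geq\sigma-\frac1{12n}\sum_jr_j\Delta_j\Bigr\}.
\]
\end{prop}

\begin{proof}
The case $\xi=\eta$ is trivial. Otherwise let $C$ be the normalization of an
irreducible curve in $Z(\sigma)$ through $\xi$ and $\eta$. Apply
Lemma~\ref{lem:flag} to each factor, with the same $\tau$. We obtain $\Phi_j$,
$\zeta_j$, $\Delta_j$, and we write $e$, $\Omega$, $\Phi$ for the block diagonal
matrices. Choose a general point of $C$, and subtract a constant from $\tau$ so
that it becomes a local parameter there. Near this point $e(\tau)$ is holomorphic
and lies in $Z(\sigma)$. The distances $\Delta_j$ do not change when we
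specialize to $\tau=0$. From now on $\Phi$ means $\Phi(0)$.

For $z\in\Cc^*$ let $D_z$ be the diagonal matrix with entries $z^{\kappa_i}$, and
put
\[
M_z(\tau)=D_z^{-1}e(0)^{-1}e(z\tau)D_z,\qquad A_z=\{P(e(0)D_zu):P\in A\}.
\]
Then $M_z(0)=1$ and $M_z'=M_z\cdot zD_z^{-1}\Omega(z\tau)D_z$. By
Lemma~\ref{lem:flag}(1) the last factor tends to $\Phi$ as $z\to0$, so
$M_z(\tau)\to\exp(\tau\Phi)$. Along a sequence $z\to0$, the spaces $A_z$ tend to
a space $A_0$ of the same dimension. For $P\in A_z$ and small $z\tau$, all
monomials of $P(M_z(\tau)u)$ have weight at least $\sigma$. In the limit the same
holds for $P(\exp(\tau\Phi)u)$, for all $P\in A_0$ and $\tau\in\Cc$.

Fix $P\in A_0$ and put
$c_\alpha(\tau_1,\dots,\tau_m)=c_{P,\alpha}((\exp\tau_j\Phi_j)_j)$. This is a
polynomial of degree at most $nr_j$ in $\tau_j$. If $\lambda\cdot\alpha<\sigma$,
it vanishes on the diagonal $\tau_1=\dots=\tau_m$. Differentiation in $\tau_j$
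acts on $\sum c_\alpha u^\alpha$ as
$\sum_{i,i'}(\Phi_j)_{ii'}u_{ji'}\,\partial/\partial u_{ji}$. By
Lemma~\ref{lem:flag}(2), $\partial c_\alpha/\partial\tau_j$ is therefore a linear
combination, with constant coefficients, of polynomials $c_{\alpha'}$ with
$\lambda\cdot\alpha'\leq\lambda\cdot\alpha+\Delta_j$.

Suppose that $c_\alpha\neq0$, and put $f_m=c_\alpha$. For $j=m-1,\dots,1$ let
$(\tau_j-\tau_{j+1})^{i_j}$ be the exact power dividing $f_{j+1}$, and put
\[
f_j=\bigl((\partial/\partial\tau_j)^{i_j}f_{j+1}\bigr)\big|_{\tau_{j+1}=\tau_j}.
\]
By induction $f_j$ is nonzero and has degree at most $n(r_j+\dots+r_m)$ in
$\tau_j$. Hence $i_j\leq n(r_{j+1}+\dots+r_m)\leq r_j/(12n)$. Now $f_1\neq0$ is
the restriction to the diagonal of the derivative of $c_\alpha$ of order
$(i_1,\dots,i_{m-1},0)$. By the previous paragraph,
\[
\lambda\cdot\alpha\geq\sigma-\sum_ji_j\Delta_j\geq
\sigma':=\sigma-\frac1{12n}\sum_jr_j\Delta_j .
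\]
Thus $(\exp\tau_j\Phi_j)_j$ lies in the set $Z(\sigma')$ attached to $A_0$, for
all $\tau_1,\dots,\tau_m$.

In the $j$-th factor choose a basis adapted to the two flags given by $\tau_j=0$
and $\tau_j=\zeta_j$, with weights $\lambda_j$ and $\lambda'_j$ respectively. In
these coordinates every monomial of every $P\in A_0$ has weight at least
$\sigma'$ for each of the $2^m$ choices of flags. This bounds
$\dim A_0=\dim A$ as claimed.
\end{proof}
\end{prg}

\section{Points of Small Height}

\begin{prg}
We use a special case of the arithmetic Bern\v{s}tein--Ku\v{s}nirenko inequality
of Mart\'inez and Sombra (\cite{MS}, Theorem 1.1 and the bound displayed after
it, with $\Delta_0$ a coordinate segment and the canonical metric). Let
$f_1,\dots,f_c$ be polynomials in $z_1,\dots,z_c$, of degree at most $R_i$ in
$z_i$, with algebraic integer coefficients. Suppose that the sum of the absolute
values of the coefficients of each of them is at most $e^\ell$ in every complex
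embedding. If $\eta\in(\Qb^*)^c$ is an isolated common zero of multiplicity
$m_\eta$, then
\begin{equation}\label{bkk}
m_\eta R_i\,h^+(\eta_i)\leq c!\,R_1\cdots R_c\,\ell\qquad(1\leq i\leq c).
\end{equation}

Give positive weights $\Lambda_i$ to the variables $z_i-\eta_i$. If $f_i$ has
weighted order at least $y_i>0$ at $\eta$, then
\begin{equation}\label{mult}
m_\eta\geq\frac{y_1\cdots y_c}{\Lambda_1\cdots\Lambda_c}.
\end{equation}
For integral weights, the substitution $z_i-\eta_i=x_i^{\Lambda_i}$ reduces this
to the fact that the multiplicity is at least the product of the orders. The
general case follows by scaling and continuity.
\end{prg}

\begin{prg}
Keep the notation of \ref{prg:Z}. Let $\Lambda_j$ be the \emph{spread} of
$\lambda_j$, that is, its largest entry minus its smallest, and assume that
$\Lambda_j>0$. Suppose that $A$ has a basis whose coefficients are algebraic
integers with all conjugates at most $e^{B_0}$ in absolute value, where
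$B_0\geq0$. Put $\ell=B_0+2\log\dim\Pc+\sum_jr_j\log2n$.

\begin{prop}\label{pr:arith}
Let $0<\varepsilon\leq1$ and let $\xi\in Z(\sigma)$ be an algebraic point. Some
irreducible subvariety of $Z(\sigma-\varepsilon\sum r_j\Lambda_j)$ contains $\xi$
and an algebraic point $\eta$ with
\[
r_jh^+(\eta_j)\leq n^2(1+n^2/\varepsilon)^{mn^2}\ell\qquad(1\leq j\leq m).
\]
\end{prop}

\begin{proof}
Put $M=\dim\Gamma\leq mn^2$, $y=\varepsilon M^{-1}\sum r_j\Lambda_j$, and
$Z_a=Z(\sigma-ay)$ for integers $a\geq0$. The equations of $Z_a$ are the
$c_{P,\alpha}$ with $P$ in the given basis and $\lambda\cdot\alpha<\sigma-ay$.
They have degree at most $r_j$ in $g_j$.

Give weight $\Lambda_j$ to the entries of $g_j$. In the expansion of
$c_{P,\alpha}((g_j(1+X_j))_j)$, the terms of degree $i_j$ in $X_j$ involve only
values $c_{P,\alpha'}(g)$ with
$\lambda\cdot\alpha'\leq\lambda\cdot\alpha+\sum i_j\Lambda_j$. So the equations
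of $Z_{a+i}$ have weighted order at least $iy$ at every point of $Z_a$.

Let $\chi(a)$ be the least codimension of a component of $Z_a$ through $\xi$.
Take the largest $a$ that minimizes $\chi(a)+a$, and put $c=\chi(a)$. Then
$a\leq M$, and
\[
\chi(a+c+1-i)\geq i\qquad(1\leq i\leq c).
\]
Let $Z$ be a component of $Z_a$ of codimension $c$ through $\xi$. We find $\eta$
on $Z$. If $c=0$, take the identity.

Otherwise choose successively linear combinations $f_i$ of the equations of
$Z_{a+c+1-i}$ such that $\{f_1=\dots=f_i=0\}$ has codimension $i$ at $\xi$. A
general combination has this property, so we may take roots of unity as
coefficients. Then $Z$ is a component of $\{f_1=\dots=f_c=0\}$, and $f_i$ has
weighted order at least $(c+1-i)y$ along $Z$.

Choose $M-c$ matrix entries which form a transcendence basis of the function
field of $Z$. The points of $Z$ at which they are roots of unity are Zariski
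dense. Take such a point $\eta$ which lies on no other component of
$\{f_1=\dots=f_c=0\}$ and is isolated in its fibre. Substitute these roots of
unity in the $f_i$, and translate by $1$ those remaining variables that vanish at
$\eta$. We obtain $c$ polynomials in $c$ variables to which \eqref{bkk} applies
with the above $\ell$. By \eqref{mult}, $m_\eta\geq c!\,y^c/\prod\Lambda$. So
each remaining entry of $\eta_j$ has height at most
\[
\frac{\ell}{r_j}\prod\frac{r\Lambda}{y}.
\]
Here the products run over the $c$ remaining entries, and $r$ and $\Lambda$ are
those of the block containing the entry. The sum of $r\Lambda/y$ over all $M$
entries is at most $n^2M/\varepsilon$. By the inequality of the means, the
product of the numbers $1+r\Lambda/y$ over all entries is at most
$(1+n^2/\varepsilon)^M$. Adding the heights of the entries of $\eta_j$ completes
the proof.
\end{proof}
\end{prg}

\section{Auxiliary Polynomials}

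\begin{prg}\label{prg:sub}
We return to \ref{prg:twist}, and write $O^*(Y)$ for a quantity of absolute value
at most $n^{O(1)}\rho Y$. Let $W=U'/U$ be a subquotient of dimension $p\geq1$,
and let $Y\geq\max(H,h(U),h(U'))$. Then $U$ and $U'$ have echelon bases with
$h^+\leq Y$.

For each basis $l$ occurring in a type, choose
$l_i'\in l_i+\langle l_1,\dots,l_{i-1}\rangle$ as follows. If possible, let
$l'_i$ vanish on $U'$. Failing that, let it vanish on $U$ if possible. Otherwise
put $l'_i=l_i$. Let $I(l)$ be the set of indices of the second kind. The forms of
the first kind span the annihilator of $U'$, and those of the first two kinds
span that of $U$. So the $l'_i$ with $i\in I(l)$ are coordinates on $W$. We use
one of these systems to identify $W$ with $\Qb^p$.

By Cramer's rule the choices can be made so that the entries of all the matrices
$l'$, of all the changes of coordinates, and of their inverses together have
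$h^+=O^*(Y)$. In particular, the preimage in $V$ of the span of some columns of a
matrix $\eta\in GL_p(\Qb)$ has height at most $nh^+(\eta)+O^*(Y)$.

The weights $c_{v,i}$ decrease with $i$. So conjugation by the diagonal matrix
$(e^{tc_{v,i}})$ does not enlarge the entries of the triangular matrices relating
$l_v$ and $l'_v$. Hence the induced norm on $W$ agrees with
\begin{equation}\label{norm}
\bigl|\bigl(e^{tc_{v,i}}l'_{v,i}(x)\bigr)_{i\in I(l_v)}\bigr|_v
\end{equation}
up to a factor between $C_v^{-1}$ and $C_v$, where $C_v$ is independent of $t$
and $\int\log C_v=O^*(Y)$. It follows that
\begin{equation}\label{low}
h_t(W)=t\,w(W)+O^*(Y),\qquad\text{where }
w(W):=\int\sum_{i\in I(l_v)}c_{v,i}=w(U')-w(U).
\end{equation}
The last equality is seen by letting $t\to\infty$.
\end{prg}

\begin{prg}\label{prg:red}
By \eqref{norm}, every nonzero $x\in W$ has $h_t(x)\geq-O^*(Y)$, and the
coordinate vectors have $h_t\leq t+O^*(Y)$. Take a basis satisfying
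\eqref{zhang}, and exchange each vector exceeding the latter bound for a suitable
coordinate vector. The resulting basis $x_1,\dots,x_p$ still satisfies
\eqref{zhang}. Give $x_i$ the weight $h_t(x_i)-p^{-1}\sum_{i'}h_t(x_{i'})$. We
call the weighted flag $G$ so obtained a \emph{reduced flag} of $W$ at $t$. Its
weights have sum $0$ and spread at most $t+O^*(Y)$.

For every subspace $S\subseteq W$,
\begin{equation}\label{red}
G(S)\leq h_t(S)-\frac{\dim S}{p}\,h_t(W)+n\log n.
\end{equation}
Indeed, if $I$ indexes a nonzero Pl\"ucker coordinate of $S$, then $S$ and the
$x_i$ with $i\notin I$ span $W$. So
$h_t(W)\leq h_t(S)+\sum_{i\notin I}h_t(x_i)$, and \eqref{zhang} gives
\eqref{red}. If $S$ is a member of $G$, it is spanned by some of the $x_i$, and
the opposite inequality holds with $-n\log n$ in place of $n\log n$.
\end{prg}

\begin{prg}
Let $\pi$ be a uniformly distributed point of the simplex
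$\{\pi_i\geq0,\ \sum\pi_i=1\}$ in $\Rr^p$, and let $b\in\Rr^p$ have sum $0$. Then
\begin{gather}
\Ee|b\cdot\pi|\geq\frac{\|b\|}{3p},\qquad
\Ee(b\cdot\pi)^2\leq\frac{\|b\|^2}{p^2},\label{mom}\\
\Ee\exp(x\,b\cdot\pi)\leq\exp(2x^2/p)\qquad
\text{for }x\in\Rr,\text{ if all }|b_i|\leq1.\label{mgf}
\end{gather}
To see this, write $\pi=X/\sum X_i$ with independent standard exponential
variables $X_i$, and recall that $\pi$ is independent of $\sum X_i$. We have
$\Ee(b\cdot X)^2=\|b\|^2$ and $\Ee(b\cdot X)^4\leq9\|b\|^4$. H\"older's
inequality gives $\Ee|b\cdot X|\geq\|b\|/3$, and \eqref{mom} follows. For
$|x|\leq p/2$, Jensen's inequality bounds the left side of \eqref{mgf} by
$\Ee\exp(x\,b\cdot X/p)=\prod(1-xb_i/p)^{-1}\leq\exp(x^2/p)$. For $|x|\geq p/2$
the trivial bound $e^{|x|}$ suffices.
\end{prg}

\begin{prg}
Call a sequence of positive numbers $t_1,\dots,t_m$ \emph{spaced} if
$t_{j+1}\geq50n^3t_j$ for all $j$.

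\begin{prop}\label{pr:main}
Let $t_1,\dots,t_m$ be spaced, let $n^{-1/2}\leq a_j\leq1$ and
$0<\varepsilon\leq1$, and let $0<\beta\leq(n^Cm\rho)^{-1}$, where $C$ is a large
absolute constant. Let $V_j=U'_j/U_j$ be subquotients of dimension $n_j$ with
$\max(H,h(U_j),h(U'_j))\leq\beta t_j$. Let $G_j$ be a reduced flag of $V_j$ at
$t_j$, with spread $\Lambda_j>0$.

Then there are weighted flags $G'_j$ on $V_j$, with the same weights as $G_j$,
such that
\begin{equation}\label{main}
\sum_j\frac{a_j\sep(G_j,G'_j)}{\sqrt{n_j}\,t_j}\ll
\Bigl(\log\rho\sum_ja_j^2\Bigr)^{1/2}+\varepsilon\sqrt n\sum_j\frac{\Lambda_j}{t_j}.
\end{equation}
The preimages in $V$ of the members of $G'_j$ have height at most $B\beta t_j$,
where $B=B(m,\varepsilon)=(n/\varepsilon)^{O(mn^2)}\rho$.
\end{prop}

\begin{proof}
Put $r_j=\lfloor qa_j\sqrt{n_j}/t_j\rfloor$, where $q\to\infty$. Terms $o(q)$ may
depend on all the other data. For large $q$ the $r_j$ satisfy the hypothesis of
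Proposition~\ref{pr:geom}. Every error of the form $\sum_jr_jO^*(\beta t_j)$ is
$O(q\gamma)$, where $\gamma=n^{O(1)}m\rho\beta$. By the choice of $C$ we have
$\gamma\leq n^{-1/2}\leq\|a\|$ and $\Lambda_j\leq2t_j$. For a uniformly chosen
monomial $u^\alpha$ of $\Pc$, the points $\alpha_j/r_j$ are independent and
become uniformly distributed in their simplices.

\emph{Construction of $A$.} A type $(l,b)$ gives on $V_j$ the coordinates $l'_i$
of \ref{prg:sub} and the corresponding subvector $b^j$ of $b$. Let $\bar b^j$ be
the mean of its entries. Put $\Xi=\|a\|\sqrt{8\log8\rho}$. We require of
$P\in\Pc$ that, for every type, its expansion in these coordinates contain only
monomials with
\begin{equation}\label{cond}
\sum_jt_j\,b^j\cdot\alpha_j\geq\sum_jt_jr_j\bar b^j-q\Xi.
\end{equation}
By \eqref{mgf} and Markov's inequality, the proportion of monomials violating
\eqref{cond} is at most $\exp(-\Xi^2/8\|a\|^2)+o(1)=1/(8\rho)+o(1)$. So for large
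$q$ we impose at most $\frac14\dim\Pc$ linear equations. Each has height
$O(q\gamma)$, and all are defined over a number field independent of $q$.

By Siegel's lemma \cite{BV}, the solution space has a basis over this field whose
heights add up to at most the sum of the heights of the equations plus
$o(q)\dim\Pc$. Let $A$ be spanned by the $\lceil\frac12\dim\Pc\rceil$ vectors of
least height in this basis. Heights are nonnegative, so each of these vectors has
height $O(q\gamma)$. As the field is fixed, we can scale them to have algebraic
integer coefficients with all conjugates at most $e^{O(q\gamma)}$. Thus
Proposition~\ref{pr:arith} applies with $\ell\ll q\gamma$.

\emph{Vanishing.} Let $\xi_j$ be the matrix of the basis $(x_{ji})_i$ defining
$G_j$, and let $\lambda_j$ be its weights. Let $P$ be one of our basis vectors.
Multiply \eqref{cond} by $\theta_{v,b}$ and sum over $b$. Every monomial of $P$
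in the coordinates $l_v'$, with exponent $\alpha'$, then satisfies
\[
\sum_jt_j\,c_v^j\cdot\alpha'_j\geq\sum_jt_jr_j\bar c_v^{\,j}-q\Xi\sum_b\theta_{v,b},
\]
where $c_v^j$ and $\bar c_v^{\,j}$ are defined like $b^j$ and $\bar b^j$. By
\eqref{norm}, $|l'_{v,i}(x)|_v\leq C_ve^{-t_jc_{v,i}}\|x\|_{t_j,v}$ on $V_j$.
Expand $P(\xi u)$ in the coordinates $l'_v$ at each place. If
$c_{P,\alpha}(\xi)\neq0$, the product formula gives
\[
0\leq\sum_{j,i}\alpha_{ji}h_{t_j}(x_{ji})-\sum_jr_jt_j\frac{w(V_j)}{n_j}
+q\Xi+O(q\gamma)=\lambda\cdot\alpha+q\Xi+O(q\gamma).
\]
The equality uses \eqref{zhang} and \eqref{low}. Hence $\xi\in Z(\sigma)$ with
$\sigma=-q\Xi-O(q\gamma)$.

\emph{Conclusion.} Take $\eta$ from Proposition~\ref{pr:arith} and put
$G'_j=G_j(\eta)$. Since $r_j\geq q/(2\sqrt n\,t_j)$, the bound for the heights
follows from \ref{prg:sub}. Apply Proposition~\ref{pr:geom} to $\xi$ and $\eta$.
As $\dim A\geq\frac12\dim\Pc$, the random variable
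$\Psi=\sum_j\min(\lambda_j\cdot\alpha_j,\lambda'_j\cdot\alpha_j)$ is at least
\[
\sigma''=\sigma-\varepsilon\sum_jr_j\Lambda_j-\frac1{12n}\sum_jr_j\Delta_j
\]
with probability at least $\frac12$. By Chebyshev's inequality,
$\sigma''\leq\Ee\Psi+(2\operatorname{Var}\Psi)^{1/2}$. There are only finitely
many possible $\lambda'_j$, so \eqref{mom} gives
\begin{align*}
\Ee\Psi&=-\frac12\sum_j\Ee|(\lambda_j-\lambda'_j)\cdot\alpha_j|
\leq-\sum_j\frac{r_j\Delta_j}{6n_j}+o(q),\\
\operatorname{Var}\Psi&\leq\sum_j\frac{2r_j^2\Lambda_j^2}{n_j}+o(q^2)
\leq8q^2\|a\|^2+o(q^2).
\end{align*}
Therefore
$\sum_jr_j\Delta_j/(12n_j)\leq q\Xi+O(q\|a\|)+\varepsilon\sum_jr_j\Lambda_j$.
Dividing by a sufficiently large $q$ gives \eqref{main}.
\end{proof}
\end{prg}

\section{Exceptional Subspaces}

\begin{prg}
Put $W=V/T$ and $p=\dim W$. By the height of a subspace of $W$ we mean the height
$h$ of its preimage. Put $H_1=\max(H,h(T))$. If $U\subseteq W$ has height at most
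$Y$, where $Y\geq H_1$, then \eqref{low} and the definition of $T$ give
\begin{equation}\label{semi}
h_t(U)\geq\mu t\dim U-O^*(Y),\qquad h_t(W)=\mu tp+O^*(H_1).
\end{equation}
Let $S(t)\subseteq W$ be spanned by the images of the solutions of \eqref{ineq}.
It is defined over $L$, since $h_t$ is Galois invariant. By \eqref{submod},
\begin{equation}\label{small}
h_t(S(t))\leq(\mu-\delta)t\dim S(t).
\end{equation}
Below, $C$ denotes sufficiently large absolute constants.

\begin{prop}\label{pr:int}
There are $m_0\ll n^4\delta^{-2}\log\rho$ and
$t_*\leq H\rho^{O(n^7\delta^{-2})}$ such that every spaced sequence of numbers
$t\geq t_*$ with $S(t)\neq0$ has fewer than $m_0$ terms.
\end{prop}

\begin{proof}
Put $m=m_0=\lceil Cn^4\delta^{-2}\log\rho\rceil$, $\varepsilon=1/(Cn^3)$,
$B=B(m,\varepsilon)$, $\beta=\delta/(n^Cm\rho B)$ and $t_*=H_1/\beta$. Suppose
that $t_1,\dots,t_m$ is such a sequence. Apply Proposition~\ref{pr:main} with
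$V_j=W$ and $a_j=1$. All errors $O^*(B\beta t_j)$ are at most
$\delta t_j/(100n)$. By \eqref{red}, applied to the line spanned by the image of
a solution, $\Lambda_j\geq\delta t_j/2$.

Two consecutive weights of $G_j$ differ by some $y\geq\Lambda_j/n$. Let $U$ be
the member of $G_j$ below this gap, and put $i=\dim U$. The weights have sum $0$,
so $G_j(U)\leq-yi(p-i)/p\leq-y/2$. By the last sentence of \ref{prg:red},
\[
h_{t_j}(U)\leq\mu t_ji-\delta t_j/(4n)+O^*(\beta t_j).
\]
By \eqref{semi}, the height of $U$ exceeds $B\beta t_j$. So $U$ is not a member
of $G'_j$, and \eqref{abel1} gives $G'_j(U)-G_j(U)\geq y$. Hence
$\sep(G_j,G'_j)\geq\Lambda_jn^{-3/2}$.

The left side of \eqref{main} is thus at least $n^{-2}\sum\Lambda_j/t_j$, and it
absorbs the last term on the right. We obtain $m\delta/n^2\ll\sqrt{m\log\rho}$,
contrary to the choice of $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:V}(1)]
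By a greedy choice, the numbers $t\geq t_*$ with $S(t)\neq0$ lie in $m_0$
intervals $[u,100n^3u]$. These intervals and $[H,t_*]$ are covered by
$O(n^7\delta^{-2}\log\rho)$ intervals $[u,2u]$.
\end{proof}
\end{prg}

\begin{prg}
The powers of $n$ disappear if each $t$ is counted with the proportion of $W$
that $S(t)$ occupies. To show this we pass to a subquotient in which $S(t)$ is
far from every subspace of small height.

\begin{prop}\label{pr:dim}
There is $t_0\leq H\rho^{(n/\delta)^{O(1)}}$ such that $S(t)\neq W$ for
$t\geq t_0$, and every spaced sequence of numbers $t_j\geq t_0$ satisfies
\[
\sum_j\dim S(t_j)\ll p\,\delta^{-2}\log\rho.
\]
\end{prop}

\begin{proof}
Put $\varepsilon=\delta/(Cn^2)$ and $B=B(m_0,\varepsilon)\geq2$. Define
$\beta_\ell=\beta_0B^\ell$ for $0\leq\ell\leq2n^2$ by the condition
$\beta_{2n^2}=\delta/(n^Cm_0\rho)$, and put $t_0=\max(t_*,H_1/\beta_0)$. Then
$S(t)\neq W$ for $t\geq t_0$, by \eqref{semi} and \eqref{small}. Discard the
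$t_j$ with $S(t_j)=0$. Fewer than $m_0$ terms remain.

For $0\leq i\leq p$ let $\varphi_{j,\ell}(i)$ be the maximum of
$\dim(S(t_j)\cap U)$ over the subspaces $U\subseteq W$ of dimension $i$ and
height at most $\beta_\ell t_j$. Such subspaces exist: add coordinate vectors to
$T$. The functions $\varphi_{j,\ell}$ increase with $\ell$, and
$\sum_i\varphi_{j,\ell}(i)\leq n^2$. So for each $j$ we have
$\varphi_{j,\ell}\neq\varphi_{j,\ell+1}$ for at most $n^2$ values of $\ell$.
Hence, for some $\ell<2n^2$, the indices $j$ with
$\varphi_{j,\ell}=\varphi_{j,\ell+1}$ account for at least half of
$\sum\dim S(t_j)$. Keep only these indices. Fix one of them, and write $t=t_j$,
$S=S(t)$ and $k=\dim S$.

Let $\psi$ be the least concave majorant of $\varphi_{j,\ell}$. Choose subspaces
$0=U_0,U_1,\dots,U_f=W$ of height at most $\beta_\ell t$ which realize the
vertices of its graph. They form a chain. Indeed, for $i<i'$ the spaces
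$U_i\cap U_{i'}$ and $U_i+U_{i'}$ have height at most $\beta_{\ell+1}t$. Since
$\dim(S\cap\,\cdot\,)$ is supermodular,
\[
\psi(\dim(U_i\cap U_{i'}))+\psi(\dim(U_i+U_{i'}))\geq
\psi(\dim U_i)+\psi(\dim U_{i'}).
\]
As $\psi$ is concave with a vertex at $\dim U_i$, this forces
$U_i\subseteq U_{i'}$.

Let $S_i$ be the image of $S\cap U_i$ in $W_i=U_i/U_{i-1}$. Put $k_i=\dim S_i$,
$p_i=\dim W_i$ and $y_i=k_i/p_i$. The $y_i$ are the slopes of $\psi$, so they
decrease. If $U_{i-1}\subseteq U\subseteq U_i$ and $U$ has height at most
$\beta_{\ell+1}t$, then
\begin{equation}\label{bal}
\dim\bigl(S_i\cap(U/U_{i-1})\bigr)=\dim(S\cap U)-\dim(S\cap U_{i-1})
\leq y_i\dim(U/U_{i-1}).
\end{equation}
By \eqref{submod} and \eqref{small},
$\sum_ih_t(S_i)\leq h_t(S)\leq(\mu-\delta)tk$. By \eqref{semi}, with
$y_{f+1}=0$,
\[
\sum_iy_ih_t(W_i)=\sum_i(y_i-y_{i+1})h_t(U_i)\geq\mu tk-O^*(\beta_\ell t).
\]
Let $G^{(i)}$ be a reduced flag of $W_i$ at $t$. By \eqref{red} we get
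$\sum_iG^{(i)}(S_i)\leq-\delta tk/2$. Since $\sum_i\sqrt{k_ip_i}\leq\sqrt{kp}$,
there is an $i$ with $k_i>0$ and
\[
G^{(i)}(S_i)\leq-\tfrac12\delta t\,a_j\sqrt{k_ip_i},\qquad
\text{where }a_j=\sqrt{k/p}.
\]

Put $V_j=W_i$ and $G_j=G^{(i)}$. Having done this for each $j$, apply
Proposition~\ref{pr:main} with $\beta=\beta_\ell$. The members of $G'_j$ satisfy
\eqref{bal}, and its weights have sum $0$. So $G'_j(S_i)\geq0$ by \eqref{abel1},
and therefore $\sep(G_j,G'_j)\geq\frac12\delta t_ja_j\sqrt{n_j}$. Since
$\Lambda_j/t_j\leq2\leq2na_j^2$, inequality \eqref{main} becomes
\[
\delta\|a\|^2\ll\|a\|\sqrt{\log\rho}+\varepsilon n^{3/2}\|a\|^2.
\]
The last term is absorbed, and
$p^{-1}\sum\dim S(t_j)=\|a\|^2\ll\delta^{-2}\log\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:V}(2)]
The height $h_t(x)$ increases with $t$. So for $\mu'\leq1$ and
$u\leq t\leq(1+\delta/2)u$,
\begin{equation}\label{gap}
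h_t(x)\leq(\mu'-\delta)t\quad\Longrightarrow\quad h_u(x)\leq(\mu'-\delta/2)u.
\end{equation}
Define $S(t)$ and $t_0$ with $\delta/2$ in place of $\delta$, and put
$u_i=t_0(1+\delta/2)^i$ for $i\geq0$. By \eqref{gap}, it suffices to place each
$S(u_i)$ in one of the allowed number of proper subspaces of $W$.

The sequence $(u_i)$ is a union of $O(\delta^{-1}\log n)$ spaced sequences. Hence
\[
\sum_i\dim S(u_i)\ll p\,\delta^{-3}\log n\log\rho.
\]
Start with the nonzero spaces $S(u_i)$, all of which are proper. As long as two
spaces have dimension less than $p/2$, replace them by their sum. We end with at
most $1+2p^{-1}\sum\dim S(u_i)$ proper subspaces of $W$. Their preimages,
together with $T$, have the required property.
\end{proof}
\end{prg}

\section{Diophantine Inequalities}

\begin{prg}
The passage from linear spaces to varieties follows \cite{EF02} and \cite{EF08}.

\begin{proof}[Proof of Theorem~\ref{th:X}]
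Lowering the weights only enlarges the set of solutions. Give weight $0$ to the
forms that vanish on $X$, which does not change $E_v$, and reorder. Then scale
the weights so that $\sum E_v=1+\delta$. A monomial basis compatible with the
filtration by powers of $l_{v,0}$ shows that
$w_{{\bf r}_v}(m)\geq r_{v,0}\sum_{i<m}H_X(i)$ for all $m$. Hence
$E_v\geq r_{v,0}/(d+1)$, and $\sum_vr_{v,0}\leq\Theta:=2d+2$. Put
$\varepsilon=\delta/\Theta$.

Let $V$ be the linear span of the image of $X$ under the $k$-th Veronese map
$x\mapsto\hat x$. Its dual is the degree $k$ part of the coordinate ring. By
\cite{EF08}, Lemma 3.3, $n\leq D\binom{k+d}d$, and the height of $V$ is
$O(dDk\binom{k+d}dH_0)$. Identify $V$ with $\Qb^n$ by a basis of monomials in the
coordinates of $\Pp^N$. At $v\notin\Sigma$ use this basis with $c_v=0$. At
$v\in\Sigma$ use a basis of monomials $l_v^\alpha$ of largest total weight, and
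give $l_v^\alpha$ the weight
\[
c_{v,\alpha}=\frac{\alpha\cdot{\bf r}_v}{k\Theta\nu_v}.
\]
This is the situation of \ref{prg:twist}, with one type for each $v\in\Sigma$,
with $\theta_v=r_{v,0}/(\Theta\nu_v)$, and with $\rho=s+1$. Since
$n\geq\binom{k+d}d$, we may take $H=n^{O(1)}H_0$.

By \eqref{hilb} and the choice of $k$, we have
$w(V)/n\geq1/\Theta+\varepsilon/2$. Let $x$ be a solution of \eqref{system} and
put $t=k\Theta h(x)$. If $t\geq2\varepsilon^{-1}\log n$, then
\[
h_t(\hat x)\leq kh(x)+\tfrac12\log n\leq\bigl(w(V)/n-\varepsilon/4\bigr)t.
\]
We have $\log n\ll d\log(2dD/\delta)$. So Theorem~\ref{th:V}(2), with
$\varepsilon/4$ in place of $\delta$, places the points $\hat x$ of large height
in the number of subspaces stated in (1).

For (2), use Theorem~\ref{th:V}(1) and cut each of its intervals into
$O(1/\varepsilon)$ intervals $[u,(1+\varepsilon/8)u]$. By \eqref{gap}, the points
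$\hat x$ belonging to one of these satisfy
$h_u(\hat x)\leq(w(V)/n-\varepsilon/8)u$. Since $h_u(V)=uw(V)+O^*(H)$, they do
not span $V$ once $u\geq n^{O(1)}sH_0$. The remaining points $\hat x$ lie in $T$.

Each of these proper subspaces of $V$ is defined over $L$, so it is annihilated
by a form of degree $k$ over $L$ which does not vanish on $X$. Expand this form
in a basis of $L/K$. One of its components does not vanish on $X$, and it
vanishes at all $K$-rational zeros of the form.
\end{proof}

\begin{remark}
The bounds in \cite{EF08} involve the number $R$ of distinct forms $l_{v,i}$
instead of $s$. We may take as types all ordered monomial bases, with
$b=(1,\dots,1,0,\dots,0)$. This replaces $\log2s$ in part (1) by $kn\log2R$, and
the bound stays polynomial in $D/\delta$ for fixed $d$.
\end{remark}
\end{prg}

\begin{prg}
We recall the setting of \cite{EF13}, \S2. At each place $v$ of a number field
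one has independent forms $L_1^{(v)},\dots,L_n^{(v)}$, with at most $R$ distinct
forms in all. One also has reals $c_{iv}$, almost all zero, with
$\sum_ic_{iv}=0$ and $\sum_v\max_ic_{iv}\leq1$. Put
\[
H_Q(x)=\prod_v\max_i|L_i^{(v)}(x)|_v^{\nu_v}Q^{-c_{iv}},\qquad
\Delta_\Lc=\prod_v|\det(L_1^{(v)},\dots,L_n^{(v)})|_v^{\nu_v},
\]
where $H_Q$ is extended to $\Qb^n$ in the usual way. Define $H_\Lc$ like
$\Delta_\Lc$, using at each place the largest determinant of any $n$ of the
forms.

\begin{cor}
Let $0<\delta\leq1$. Consider the inequality
$H_Q(x)\leq\Delta_\Lc^{1/n}Q^{-\delta}$ in $x\in\Qb^n$, for
$Q\geq\max(H_\Lc^{1/R},n^{1/\delta})$. Outside $O(n^{10}\delta^{-2}\log R)$
intervals $[Q_i,Q_i^2]$, its solutions lie in one fixed proper subspace. There
are $O(n^{10}\delta^{-3}\log R)$ proper subspaces, defined over the ground field,
such that for each $Q$ one of them contains all solutions.
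\end{cor}

\begin{proof}
Make one of the systems of forms the coordinate system. This leaves $\Delta_\Lc$
and $H_\Lc$ unchanged. Every coefficient is now a determinant up to sign, so we
may take $H=1+\log H_\Lc$. Use the weights
$(\max_{i'}c_{i'v}-c_{iv})/(n\nu_v)$, arranged in decreasing order, and the types
with $b=(1,\dots,1,0,\dots,0)$. Then $\rho\leq nR^n$.

For $t=n\log Q$ we have $h_t(x)\leq\log H_Q(x)+tw(V)/n+\frac12\log n$. Since
$\Delta_\Lc\leq H_\Lc$, the solutions satisfy \eqref{ineq} with $\delta/(2n)$ in
place of $\delta$ once $t\geq4n^2H/\delta$. The smaller admissible values of $t$
lie in $O(\log(nR/\delta))$ intervals $[u,2u]$. So Theorem~\ref{th:V}(1) gives
the first claim. The second follows from the gap principle of \cite{EF13},
Proposition 4.2: for $Q_0\geq n^{1/\delta}$, one proper subspace defined over the
ground field serves all $Q\in[Q_0,Q_0^{1+\delta/2})$.
\end{proof}
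\end{prg}

\begin{prg}
For $n=2$ we remove the factor $\log(\delta^{-1}\log2d)$ from the quantitative
Roth theorem of \cite{Ev10}, Theorem 1.1. Here $H(\cdot)=\exp h^+(\cdot)$.

\begin{cor}
Let $\xi$ be a real algebraic number of degree $d\geq2$, and let $0<\delta\leq1$.
The inequality $|\xi-\alpha|\leq H(\alpha)^{-2-\delta}$ has
$O(\delta^{-3}\log d)$ solutions $\alpha\in\Qq$ with
$H(\alpha)\geq\max(H(\xi),2)$.
\end{cor}

\begin{proof}
Let $L$ be the normal closure of $\Qq(\xi)$. At an infinite place $v$ take
$l_v=(x_1-\xi_vx_2,\,x_2)$ and $c_v=(1,0)$, where $\xi_v$ is the conjugate that
$v$ embeds as $\xi$. At the finite places take the coordinates and $c_v=0$. Then
$\rho=d+1$ and $H=1+h^+(\xi)$. Every line $U$ has $w(U)\geq1-1/d$, so
$\mu=\frac12$ and $T=0$.

Write a solution as $x_1/x_2$ in lowest terms, and put
$t=(2+\delta)\log H(\alpha)$. Then
$h_t(x)\leq\log H(\alpha)+\frac12\log2\leq(\frac12-\frac\delta{12})t$ for
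$t\geq5/\delta$. By Theorem~\ref{th:V}(1), the heights of the solutions in
question lie in $O(\delta^{-2}\log d)$ intervals $[Q,Q^2]$. For $Q\geq2$, at most
two solutions have height in $[Q,Q^{1+\delta/2})$ (\cite{Ev10}, Proposition 1.3).
\end{proof}
\end{prg}

\section{Examples}

\begin{prg}
The dependence on $\delta$ and $\rho$ in Theorem~\ref{th:V}(1) is best possible,
even if the intervals are lengthened and the threshold is raised.

\begin{thm}\label{th:low}
There is an absolute constant $c>0$ with the following property. Let $R\geq3$ be
an integer, $0<\delta\leq c$ and $\omega\geq3$. There are a number field $L$ and
twisted heights on $\Qb^2$, with the $R$ types $((x_1-ix_2,\,x_2),(1,0))$ for
$1\leq i\leq R$, such that \eqref{ineq} has a solution outside $T$ for at least
$c\,\delta^{-2}\log R$ values of $t$. These values and their successive ratios
exceed $\omega$, and the solutions are pairwise non-proportional.
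\end{thm}

\begin{proof}
For $m\geq\log R$ let $F(\sigma)$ be the probability that a sum of $m$
independent uniform variables in $[0,1]$ is at most $\sigma$. By the central
limit theorem there is $c_0>0$ such that, for every $i\geq1$, a sum of $i$ such
variables is at most $i/2-c_0\sqrt i$ with probability at least $0.4$. Split the
variables into $\lfloor\log_3R\rfloor$ nearly equal groups. We find an absolute
$c'>0$ such that
\[
RF(\sigma_0)\geq1.2\qquad\text{for }\sigma_0=m/2-3c'\sqrt{m\log R}.
\]
Take $m=\lfloor(c'/2\delta)^2\log R\rfloor$. If $c$ is small, then $m\geq\log R$
and $\sigma_0>0$.

Dyson's lemma (\cite{EV}, Theorem 0.4) says the following. If a nonzero
polynomial of multidegree at most $r_1\geq\dots\geq r_m$ has index at least
$\sigma$, for the weights $1/r_j$, at the $R$ points $(i,\dots,i)$, then
\[
RF(\sigma)\leq\prod_j\Bigl(1+(R-2)\sum_{j'>j}r_{j'}/r_j\Bigr).
\]
Choose integers $r_j$ with $r_j/r_{j+1}>\omega$ such that the right side is less
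than $1.2$. Let $Y\to(\Pp^1)^m$ be a birational morphism from a smooth projective
variety on which the ideals $((z_j-i)^{r_j})_j$ of these points become Cartier
divisors $E_i$. Put $E=\sum E_i$, and let $M$ be the pull-back of
${\mathcal O}(r_1,\dots,r_m)$. Then $M-\sigma E$ is not big for rational
$\sigma\geq\sigma_0$. As $M$ is big, $M-\sigma E$ is not pseudo-effective for
$\sigma>\sigma_0$. Fix a rational $\sigma$ with
$\sigma_0<\sigma\leq m/2-c'\sqrt{m\log R}$.

A divisor which is not pseudo-effective is negative on some covering family of
irreducible curves (\cite{BDPP}, Theorem 0.2). So there is a curve $C$ over $\Qb$
with $M\cdot C<\sigma E\cdot C$, on which the functions $z_j$ are distinct from
each other and from $1,\dots,R,\infty$. Let $z\in C(\Qb)$ have large height, and
let $L$ be its field of definition. In the rest of this paragraph $O(1)$ is
independent of $z$. Put
\[
y(v)=\max_i\min_jr_j\log^+\frac1{|z_j-i|_v},\qquad
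\bar y=\int y,\qquad t_j=\frac{\bar y}{r_j}.
\]
The $E_i$ are disjoint, so $\bar y=h_E(z)+O(1)$. At $v$ use an index $i$
attaining the maximum, with $\theta_v=y(v)/\bar y$. Then
$h_{t_j}(z_j,1)\leq h^+(z_j)+O(1)$. On $C$ the quotient $h_M/h_E$ tends to
$M\cdot C/E\cdot C<\sigma$. So the numbers
$\delta_j=\frac12-h_{t_j}(z_j,1)/t_j$ satisfy
\[
\textstyle\sum_j\delta_j\geq c'\sqrt{m\log R},\qquad\delta_j\leq1,
\]
once the height of $z$ is large enough.

We have $\mu\geq\frac12$, and $T$ is $0$ or one of the lines $x_1=ix_2$. Hence
$(z_j,1)\notin T$. By Theorem~\ref{th:V}(1), the $i$-th largest $\delta_j$ is at
most $O(\sqrt{i^{-1}\log R})$. Let $J$ be the number of $j$ with
$\delta_j\geq\delta$. Then
\[
c'\sqrt{m\log R}\leq m\delta+O(\sqrt{J\log R})
\leq\tfrac12c'\sqrt{m\log R}+O(\sqrt{J\log R}),
\]
so $J\gg m\gg\delta^{-2}\log R$.
\end{proof}

\begin{remark}
The solutions span distinct lines. So for $n=2$ the bound in
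Theorem~\ref{th:V}(2) is sharp in $\rho$, and is within a factor $O(\delta^{-1})$
of the truth. The field $L$ varies in this construction, which says nothing about
rational approximations to a fixed algebraic number.
\end{remark}
\end{prg}

\begin{prg}\label{prg:cone}
Finally, an exceptional subvariety can have degree greater than $\deg X$. Let
$X\subseteq\Pp^3$ be the cone $x_0x_2=x_1^2$. Let $K=\Qq$ and $L=\Qq(\sqrt2)$,
and let $\Sigma$ consist of the two real places. For $v\in\Sigma$ let
$\xi_v\in L$ be the element that $v$ embeds as $\sqrt2>0$. For $0\leq j\leq3$
give the weight $0.33j$ to the form
\[
f_j=\sum_i\binom ji(-\xi_v)^{j-i}x_i.
\]
The equation of $X$ is $f_0f_2=f_1^2$, which is homogeneous for these weights. So
all monomial bases of a given degree have the same total weight. Using the
monomials of degree at most one in $f_1$, we find $E_v=0.33(0+2+3)/3$. Thus
$\sum E_v=1.1$, in the convention of \cite{Fe} as well as in ours.

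For positive integers $a,b$ with $a^2-2b^2=1$, the point $x=(b^3,ab^2,a^2b,a^3)$
lies on $X$. It has $h(x)=3\log b+O(1)$ and $f_j(x)=b^{3-j}(a-\xi_vb)^j$. Since
$\nu_v=\frac12$,
\[
\nu_v\log(|f_j(x)|_v/|x|_v)\leq-j\log b+O(1),
\]
and for $j=0$ the left side is at most $0$. So \eqref{system} holds for all large
$b$. These solutions are Zariski dense in a twisted cubic, which has degree
$3>\deg X$.
\end{prg}

\end{document}
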